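\documentclass[a4paper,oneside,10pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\parskip\smallskipamount

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{intro}{Theorem}
\newtheorem*{intro2}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\IN{\mathbb N}\def\IZ{\mathbb Z}\def\IR{\mathbb R}\def\IC{\mathbb C}\def\IH{\mathbb H}
\def\dx{\mathrm d}\def\ii{\mathrm i}\def\Ord{\mathrm O}
\def\Zeta{\mathcal Z}\def\Q{\mathcal Q}\def\F{\mathcal F}\def\Pol{\mathcal P}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\ve{\mathbf e}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On the Selberg Zeta function in the whole plane\\ for degenerating surfaces of finite geometry}
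\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Selberg Zeta function of degenerating geometrically finite hyperbolic surfaces, divided by the contribution of the pinched geodesics. Schulze proved that this quotient converges if $\re(s)>1/2$. For compact surfaces he found a correcting factor that gives convergence if $\re(s)\ne1/2$, and he left the critical axis open. We prove that the corrected quotient converges on the whole plane, for surfaces of finite or infinite area, with the optimal error $\Ord(\ell^2)$. It is a convergent power series in $\exp(-2\pi^2/\ell\pm2\pi\ii\tau)$, where $\ell$ and $\tau$ are the lengths and twists of the pinched geodesics, with coefficients of Gevrey class 2 in $\ell$. The constant $2\pi^2$ and the resulting Gevrey regularity are optimal. The proof uses a transfer operator built from a spiralling ideal triangulation.
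\end{abstract}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
A family of hyperbolic surfaces \emph{degenerates} if some disjoint simple closed geodesics shrink to length zero while the rest of the geometry converges. We describe such families by Fenchel--Nielsen coordinates. Fix a connected oriented surface of finite type with a decomposition into pairs of pants. A parameter $\lambda$ assigns a length $\ell(d)\ge0$ to each curve $d$ of the decomposition, and a twist $\tau(d)$, measured in full turns, to each interior curve. The resulting complete surface $Y_\lambda$, which may be disconnected, has
\begin{itemize}
\item a funnel at each boundary curve of positive length,
\item a cusp at each boundary curve of length zero,
\item two cusps in place of each interior curve of length zero.
\end{itemize}
We fix $\lambda_0$ such that the set $S$ of curves of length zero is not empty, and consider $\lambda$ near $\lambda_0$. Let $S^\circ$ consist of the interior curves in $S$. An interior curve has two \emph{sides} and a boundary curve has one. The set $\tilde S$ of sides of curves in $S$ is thus the set of cusps of $Y_{\lambda_0}$. We put $\abs\ell^2=\sum_{d\in S}\ell(d)^2$, and write $\lambda^0$ for the parameter obtained from $\lambda$ by setting these lengths equal to zero.

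For $\re(s)>1$ the Selberg Zeta function of $Y_\lambda$ is
\[
\Zeta_\lambda(s)=\prod_c\prod_{k=0}^\infty\bigl(1-e^{-(s+k)\ell(c)}\bigr)^2,
\]
where $c$ runs through the unoriented primitive closed geodesics. It continues meromorphically to $\IC$ \cite{guillope}. Let $\Zeta_{d,\lambda}$ be the factor of the curve $d$, or $1$ if $\ell(d)=0$. Our subject is the quotient
\[
\Q(\lambda,s)=\Zeta_\lambda(s)\Big/\prod_{d\in S}\Zeta_{d,\lambda}(s).
\]
Following work of Hejhal \cite{hejhal} and Wolpert \cite{wolpert}, Schulze \cite{schulze} proved Wolpert's conjecture that $\Q(\lambda,s)\to\Zeta_{\lambda_0}(s)$ if $\re(s)>1/2$. See also \cite{jl,ajs} for the case of finite volume.

In order to pass the critical axis, Schulze introduced two matrices $C(\lambda,s)$ and $D(\lambda,s)$, indexed by $\tilde S$. We recall them in section \ref{eisenstein}. The matrix $\Phi=C(\lambda^0,s)$ is the scattering matrix between the cusps of $Y_{\lambda^0}$, and by \cite[Lemma 3.5]{schulze}
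\begin{equation}\label{DCX}
D=1+CX,\qquad X_{ij}=(2s-1)\frac{4^{-s}\Gamma(s)^2}{\Gamma(s+1/2)^2}\,\Sigma_{ij}\,\ell(j)^{2s-1}.
\end{equation}
Here $\Sigma_{ii}=1/\cos\pi s$, $\Sigma_{ij}=1$ if $i,j$ are the two sides of an interior curve, and $\Sigma_{ij}=0$ otherwise. Throughout, $\ell^{2s-1}$ means $0$ if $\ell=0$. For compact surfaces Schulze showed that $\det D\cdot\Q\to\Zeta_{\lambda_0}$ if $\re(s)\ne1/2$ \cite[Theorem 3.23]{schulze}. His proof uses the functional equation, and he left the behaviour on the critical axis open.

We know of two later developments that reach this axis. Falliero \cite{falliero} pinches the boundary of one funnel and obtains convergence on $\re(s)>0$ for the product of $\Q$ with a weighted hyperbolic Eisenstein series. Stan \cite{stan} proves convergence on $\IC$ for a rescaled spin Zeta function, and Anghel, Moroianu and Stan \cite{ams} give a partial expansion for its logarithmic derivative. These two papers assume holonomy $-1$ along the pinched curves, so the limit has no continuous spectrum.

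We answer Schulze's question, remove the compactness assumption, and determine the rate of convergence. Put $\Pol=(1/2+\IZ)\cup(-\IN_0)$.

\begin{intro}
As $\lambda\to\lambda_0$,
\[
\det D(\lambda,s)\cdot\Q(\lambda,s)=\Zeta_{\lambda^0}(s)+\Ord(\abs\ell^2)\ \longrightarrow\ \Zeta_{\lambda_0}(s),
\]
locally uniformly on $\IC\setminus\Pol$. Near $s_0\in\Pol$ the same holds after multiplication by a fixed power of $s-s_0$. For every $\lambda_0$ the exponent $2$ is optimal.
\end{intro}

This is the leading term of an exact formula. For $d\in S^\circ$ put
\[
q_d=\exp\bigl(-2\pi^2/\ell(d)+2\pi\ii\tau(d)\bigr),\qquad q_d=0\ \text{ if }\ell(d)=0.
\]

\begin{intro}
For $s$ in a compact subset of $\IC\setminus\Pol$ and $\lambda$ near $\lambda_0$, the function $\det D\cdot\Q$ is a convergent power series in the $q_d$ and $\bar q_d$. Its coefficients do not depend on the twists along $S$. The coefficients and the sum are of Gevrey class $2$ up to $\ell=0$.
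\end{intro}

We compute the leading coefficient of $q_d$ as a series of Bessel functions. It shows that in general the twists contribute a term of the exact order $e^{-2\pi^2/\ell}$, and that $\det D\cdot\Q$ lies in no smaller Gevrey class. In particular it need not be real analytic. The full statement, theorem \ref{main}, also describes the uncorrected quotient.

\begin{intro2}
The function $\Q$ is a polynomial in the $\ell(d)^{2s-1}$ whose coefficients are series as in the last theorem. Locally uniformly on $\IC\setminus\Pol$,
\[
\Q(\lambda,s)=\Zeta_{\lambda^0}(s)\det(1-\Phi X)+\Ord\Bigl(\abs\ell^2\prod_{j\in\tilde S}\bigl(1+\abs{\ell(j)^{2s-1}}\bigr)\Bigr).
\]
\end{intro2}

This gives the optimal rate in Wolpert's conjecture, and it locates the limits of resonances on the left of the critical axis. All our estimates are local in $s$.

The proofs use a transfer operator in place of the resolvent. We triangulate $Y_\lambda$ by ideal triangles that spiral around the pinched geodesics, as in Thurston's work \cite{thurston}, and code geodesics as Series \cite{series} does for the modular surface. A whole passage through a collar is a single step of the code. The operator is modelled on Mayer's \cite{mayer}; see \cite{mp} for such operators on other surfaces with cusps. Its entries are sums over cyclic groups, and their singular parts at $\ell=0$ have rank one. An analogue of the fact that a rational number has exactly two continued fraction expansions shows that removing these parts multiplies the Fredholm determinant by exactly $\det D$.

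Section \ref{geometry} contains the coding. Section \ref{transfer} treats first the cyclic sums and then the transfer operator. In section \ref{applications} we identify the scattering data and prove the results above. An appendix collects standard facts on Gevrey functions and determinants.

\section{Surface geometry}\label{geometry}
\subsection{Spiralling triangulations}
Each boundary circle of a pair of pants carries a coordinate $\vartheta\in\IR/\IZ$, proportional to arc length, that vanishes at the foot of the perpendicular to a chosen second boundary component. For a cusp, $\vartheta$ is the corresponding horocyclic coordinate. All circles are oriented by the same rule, such that $\vartheta=\re z+\mathrm{const}$ in a cusp of width one at $\infty$. The sides $i,j$ of an interior curve $d$ are glued by $\vartheta_i+\vartheta_j=\tau(d)$. We write $\mu$ for the list of all coordinates of $\lambda$ except the twists along $S^\circ$, and $\mu_0$ for its value at $\lambda_0$.

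Let $S^*$ be the union of $S$ with the set of boundary curves. Remove the funnels from $Y_\lambda$ and cut along $S^\circ$. Each of the resulting \emph{pieces} has at least one boundary geodesic or cusp. Fix a topological ideal triangulation of each piece and an orientation of each $d\in S^*$. Straighten the edges to complete geodesics that run into the cusps, or spiral towards the curves $d\in S^*$ in the chosen direction. These geodesics are disjoint and cut the interior of each piece into ideal triangles \cite{thurston,fg}.

Write a component of $Y_\lambda$ as $\Gamma\backslash\IH$. The lifts of the edges are called \emph{seams} and their endpoints \emph{vertices}. The lifts of the closed geodesics $d\in S^*$ are called \emph{leaves}. Exactly one endpoint of a leaf is a vertex, since the two sides of a curve spiral in the same direction. Sums over $\Gamma$-orbits will always include all components of $Y_\lambda$.

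Put a vertex at $\infty$. The seams ending there are vertical lines, and we call their real endpoints \emph{feet}. The feet form finitely many orbits under the stabiliser of $\infty$. If the stabiliser is parabolic, they are discrete in $\IR$. If it is hyperbolic with second fixed point $o$, they accumulate only at $o$ and $\infty$. They then lie on both sides of $o$ for an interior curve, and on one side for the boundary of a funnel. Adjacent feet are joined by a seam, and the open interval between them is a \emph{gap}. Every limit point of $\Gamma$ other than $\infty$ and $o$ is a foot or lies in a gap. Since seams accumulate only at leaves,
\begin{equation}\label{LF}
\text{all seams that pass close enough to a given point of $\IH$ share an endpoint.}
\end{equation}

A \emph{lifted side} $\fa$ consists of a vertex, say $\infty$, and a component $K_\fa$ of $\IR\setminus\{o\}$ that contains feet. For a cusp, $K_\fa=\IR$. We put $J_\fa=\partial\IH\setminus K_\fa$, a closed arc or a point. In a suitable affine coordinate $z$ with $0\in K_\fa$, the stabiliser is generated by
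\begin{equation}\label{gen}
z\longmapsto e^lz+[1],\qquad\text{where}\quad[y]=\frac{e^{ly}-1}l,\quad l=\pm\ell(d),
\end{equation}
and $[y]=y$ if $l=0$. Then $o=-1/l$, and $z=[y]$ parametrises $K_\fa$. Up to sign and translation, $y$ is the coordinate $\vartheta$, transferred to $K_\fa$ by orthogonal projection. The density
\[
\omega_\fa=\abs{\dx z}/\abs{1+lz}
\]
depends only on $\fa$, and it equals $\abs{\dx y}$ on $K_\fa$.

\begin{lem}\label{analytic}
In the universal cover of each piece, the vertices and the coordinates $\vartheta$ depend real analytically on $\mu$ near $\mu_0$. This includes negative values of $\ell(d)$, $d\in S$, if these are taken to mean the length $\abs{\ell(d)}$ with the opposite direction of spiralling.
\end{lem}
\begin{proof}
Glue two ideal triangles with the shears $(l_1+l_2-l_3)/2$, $(l_2+l_3-l_1)/2$ and $(l_3+l_1-l_2)/2$. The completion is a pair of pants with boundary lengths $\abs{l_k}$, and the sign of $l_k$ gives the direction of spiralling \cite{fg}. Its holonomy and its vertices are therefore analytic in $(l_1,l_2,l_3)\in\IR^3$. By \eqref{gen}, so are the second fixed points $-1/l\in\partial\IH$ and the coordinates $y$. The origin of $\vartheta$ is the mean of the values of $y$ at the two fixed points of the chosen neighbouring boundary element, so it is analytic too. A piece is assembled from pairs of pants along curves of positive length, by isometries that are analytic in these data and in the twists.
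\end{proof}

\subsection{Flags and chains}
\begin{dfn}
A \emph{flag} $\phi$ consists of an open arc $I(\phi)\subset\partial\IH$ cut off by a seam, and of one endpoint of this arc, the \emph{head}. The other endpoint is the \emph{tail}. The \emph{sign} of $\phi$ is $+$ if $I(\phi)$ runs anticlockwise from tail to head, and $-$ otherwise. We call $\phi'$ a \emph{successor} of $\phi$, written $\phi\to\phi'$, if the tail of $\phi'$ is the head of $\phi$ and $I(\phi')\subsetneq I(\phi)$. A \emph{chain} is a sequence of flags with $\phi_k\to\phi_{k+1}$.
\end{dfn}
Signs alternate along a chain. The \emph{head side} of $\phi$ is the lifted side $\fa$ at the head for which $K_\fa$ contains the tail. The \emph{tail side} is defined symmetrically. The group $\Gamma$ acts freely on flags. The set $\mathcal O$ of orbits is finite and independent of $\lambda$.

Each flag has a unique M\"obius coordinate $z_\phi$ on $\partial\IH$, possibly reversing the orientation, in which the head is $\infty$, $I(\phi)=(0,\infty)$, and the stabiliser of the head is generated by \eqref{gen} for some $l=l_\phi$. The number $l_\phi$ depends only on the head side and the sign, and it changes sign with the latter. Let $\dots<x_{-1}<x_0=0<x_1<\cdots$ be the feet on the head side, and put
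\[
I^*(\phi)=(x_1,\infty),\qquad I_*(\phi)=(x_{-1},0).
\]
The successors $\phi'$ of $\phi$ correspond to the feet $x>0$. If $x^-<x<x^+$ are adjacent feet, then in the coordinate $z_\phi$
\begin{equation}\label{succ}
I(\phi')=(x,\infty),\qquad I^*(\phi')=(x,x^+),\qquad I_*(\phi')=(-\infty,x^-).
\end{equation}
If $l_\phi<0$ and the curve at the head is interior, all feet beyond $o$ give successors. We call these \emph{crossing}.

By \eqref{succ}, the closure of $I(\phi_{k+2})$ lies in $I(\phi_k)$. Hence the vertices of a chain are distinct, and by \eqref{LF} a compact subset of $\IH$ meets only finitely many of its seams. In particular, the arcs of a chain $(\phi_k)_{k\ge0}$ shrink to a point.

\begin{lem}\label{periodic}
Let $\gamma\in\Gamma$. A chain $(\phi_k)_{k\in\IZ}$ with $\gamma\phi_k=\phi_{k+n}$ for some $n>0$ and all $k$ exists if and only if $\gamma$ is hyperbolic and its axis is not a leaf. The chain is unique up to a shift of the index.
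\end{lem}
\begin{proof}
Suppose that the chain exists. Then $\gamma^2$ maps the closure of $I(\phi_k)$ into $I(\phi_k)$. So $\gamma$ is hyperbolic, its attracting fixed point $\xi_+$ lies in every $I(\phi_k)$, and its repelling fixed point $\xi_-$ lies outside their closures. The axis crosses seams and is therefore not a leaf. Call a flag \emph{reduced} if $\xi_-\in I_*(\phi)$ and $\xi_+\in I^*(\phi)$. By \eqref{succ}, all $\phi_k$ are reduced.

Now let $\gamma$ be hyperbolic with an axis that is not a leaf. It suffices to show that the reduced flags form a single bi-infinite chain, for $\gamma$ permutes them. As $\Gamma$ is discrete, $\xi_\pm$ are neither vertices nor endpoints of leaves. The axis crosses two sides of some triangle. Put their common vertex at $\infty$, with $\xi_-<\xi_+$. If $(x^-,x)$ is the gap containing $\xi_-$, the flag with arc $(x,\infty)$ and head $\infty$ is reduced. So reduced flags exist.

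A seam carries at most one reduced flag, so the reduced flags are ordered along the axis. If $\phi$ is reduced, then $\xi_+$ lies in a gap $(x,x^+)$ with $x>0$, and the successor at $x$ is reduced by \eqref{succ}. The seams crossed in between are vertical with feet in $(0,x)$. None of them carries a reduced flag, because the gaps next to these feet contain neither $\xi_-$ nor $\xi_+$. Thus the next reduced flag after $\phi$ exists and is a successor of $\phi$.

Exchanging head and tail and passing to the complementary arc reverses the arrows and exchanges $I^*$ with $I_*$. So the same argument applies backwards. We obtain a bi-infinite chain of consecutive reduced flags. Its seams do not accumulate on the axis, and hence it contains all reduced flags.
\end{proof}

\begin{lem}\label{finite}
Let $\fa,\fb$ be lifted sides in the same copy of $\IH$, and let $\epsilon,\epsilon'$ be signs. Consider the chains $\phi_0\to\dots\to\phi_n$, $n\ge0$, in which $\phi_0$ has tail side $\fa$ and sign $\epsilon$, and $\phi_n$ has head side $\fb$ and sign $\epsilon'$. There is exactly one such chain if $J_\fa\cap J_\fb=\emptyset$, and there is none otherwise.
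\end{lem}
\begin{proof}
Let $w,v$ be the vertices of $\fa,\fb$. The vertices of a chain are distinct, and seams do not cross leaves. So for a chain from $w$ to $v$, the first tail side is the lifted side at $w$ whose arc $K$ contains $v$, and symmetrically at the other end. The conditions $v\in K_\fa$ and $w\in K_\fb$ together are equivalent to $J_\fa\cap J_\fb=\emptyset$. It remains to prove that distinct vertices $w,v$ are joined by exactly one chain with the given signs.

The sign $\epsilon'$ prescribes on which side of $v$ the arc $I(\phi_n)$ lies. Let $v^*$ be the germ of an open arc adjacent to $v$ on that side. The arcs $I^*(\phi_k)$ decrease, so all of them must contain $v^*$.

The arcs $I^*(\phi_0)$ of the flags with tail $w$ and sign $\epsilon$ are exactly the gaps at $w$. The arcs $I^*(\phi')$ of the successors of $\phi$ are exactly those gaps at the head of $\phi$ that lie in $I^*(\phi)$. Now $v$ is a limit point and is not the second endpoint of a leaf. So the condition $v^*\subset I^*(\phi_k)$ selects exactly one $\phi_0$, and it selects exactly one $\phi_{k+1}$ as long as the head of $\phi_k$ is not $v$. If the head is $v$, the sign is $\epsilon'$, and the chain must end because no vertex occurs twice.

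Suppose that this never happens. Then the arcs $I(\phi_k)$ contain $v$ and shrink to it. A seam ending at $v$ would cross the seam of $\phi_k$ for large $k$, which is impossible.
\end{proof}

\section{The transfer operator for geometrically finite surfaces}\label{transfer}
The main result of this section, theorem \ref{splitting}, splits the transfer operator into an explicit part of finite rank and a part that is regular in the following sense.

\begin{dfn}
A smooth function $f$ of real variables with values in a Banach space is of \emph{Gevrey class $\sigma$} if $\norm{\partial^\nu f}\le C_0^{\abs\nu+1}(\nu!)^\sigma$ for some $C_0$ and all $\nu$.

A family $f(\mu,q,q',s)$, where $q,q'\in\IC^{S^\circ}$, is \emph{regular} on an open set $\Omega\subset\IC$ if the following holds. For each open $V\Subset\Omega$ there is a polydisc $\Delta$ about $q=q'=0$ such that $\mu\mapsto f(\mu,\cdot)$ is of Gevrey class 2 near $\mu_0$, with values in the bounded holomorphic functions on $\Delta\times V$. Negative lengths are allowed here. We use the same word if $\mu$ is replaced by a real parameter $\eta$ near $0$.
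\end{dfn}
Statements about such families refer to $s$ in an arbitrary bounded set, and to parameters in a neighbourhood of the base point that depends on this set.

\subsection{Elementary sums}
Fix $\rho,M>0$. For a bounded holomorphic function $f(p)=\sum f_kp^k$ on $\abs p<\rho$ and small real $\eta$, put
\begin{equation}\label{FG}
F(u)=\Bigl(\frac\eta{\sinh\eta u}\Bigr)^{2s}f(\eta\coth\eta u),\qquad
G(u)=\Bigl(\frac{\abs\eta}{\cosh\eta u}\Bigr)^{2s}f(-\eta\tanh\eta u).
\end{equation}
For $\eta=0$ this means $F(u)=u^{-2s}f(1/u)$. With Euler's Beta function $\mathrm B$, define
\[
\kappa=\abs{2\eta}^{2s-1}\mathrm B(s,s),\qquad
\beta(f)=\sum_{k\ge0}\frac{(1/2)_k}{(s+1/2)_k}\,f_{2k}\,\eta^{2k}.
\]
The functional $\beta$ is analytic in $(\eta,s)$ apart from simple poles at $s\in-1/2-\IN_0$. Termwise integration gives, for $\re(s)>1/2$,
\begin{equation}\label{beta}
\kappa\,\beta(f)=\int_{-\abs\eta}^{\abs\eta}(\eta^2-p^2)^{s-1}f(p)\,\dx p.
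\end{equation}

Both propositions below use an estimate for
\[
\Psi(\eta,u)=\Bigl(\frac x{\sinh x}\Bigr)^{2s}f\Bigl(\frac{x\coth x}u\Bigr),\qquad x=\eta u.
\]
Let $\Theta$ be the double sector $\abs{\arg(\pm x)}\le\pi/3$. Its $1$-neighbourhood is star-shaped and stays away from $\pi\ii\IZ\setminus\{0\}$. On this neighbourhood, $\abs{\log(x/\sinh x)}$ and $\abs{x\coth x-1}$ are at most $C_0\abs x$. Choose $R_0$ with $(1+C_0)/R_0<\rho/2$. Suppose that $\abs u\ge R_0$, that $\eta$ is small, and that $\eta u$ lies within distance $1/2$ of $\Theta$. Then $\Psi(\cdot,u)$ is holomorphic on the disc of radius $1/(2\abs u)$ about $\eta$, and Cauchy's inequality gives
\begin{equation}\label{cauchy}
\abs{\partial_\eta^k\Psi(\eta,u)}\le k!\,(2\abs u)^k\,e^{C_0\abs s(2\abs{\eta u}+1)}\norm f_\infty.
\end{equation}
We fix an integer $R$ that is large compared with $R_0$ and $M$.

\begin{prop}\label{sumF}
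There are operators $H(\eta,s)\colon H^\infty(\abs p<\rho)\to H^\infty(\abs w<M)$, even in $\eta$ and regular on $\IC\setminus\Pol$, such that
\[
\sum_{n\ge R}F(w+n)=(Hf)(w)+\frac\kappa{2\cos\pi s}\,\beta(f)\qquad\text{if }\re(s)>1/2,\ s\notin\Pol.
\]
The poles of $H$ are simple, and the residues have rank at most one.
\end{prop}
\begin{proof}
It suffices to verify the identity for real $s$. Put $R'=R-1/2$. The residue theorem gives the Abel--Plana formula in the form
\[
\sum_{n\ge R}F(w+n)=\int_{R'}^\infty F(w+\zeta)\,\dx\zeta
+\sum_\pm\int_{R'}^{R'+e^{\pm\pi\ii/4}\infty}\frac{F(w+\zeta)}{e^{\mp2\pi\ii\zeta}-1}\,\dx\zeta.
\]
On and between the two rays, $u=w+\zeta$ satisfies $\abs u\ge R_0$ and $\abs{\arg u}\le\pi/3$, and $F(u)=u^{-2s}\Psi(\eta,u)$. On the rays the kernels are $\Ord(e^{-4\abs u})$. For bounded $s$ and small $\eta$, \eqref{cauchy} bounds the $k$-th $\eta$-derivative of the last two integrals by a constant times $2^kk!\int_0^\infty t^ke^{-t}\dx t=2^kk!^2$. So these integrals are regular on $\IC$.

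The first integral differs from $\int_{R'}^\infty F(u)\,\dx u$ by an integral over a bounded segment, which is analytic in $(\eta,s)$. Put $P=\eta\coth\eta R'$. Let $V_-,V_0,V_+$ be the integrals of $\abs{p^2-\eta^2}^{s-1}f(p)$ over $[-P,-\abs\eta]$, $[-\abs\eta,\abs\eta]$ and $[\abs\eta,P]$. The substitution $p=\eta\coth\eta u$ gives $\int_{R'}^\infty F=V_+$, and $V_0=\kappa\beta(f)$ by \eqref{beta}.

Let $W_\pm$ be the integral of $(p^2-\eta^2)^{s-1}f(p)$ from $-P$ to $P$ along the upper and the lower semicircle, respectively, with the principal branch at $P$. These functionals are analytic in $\eta$ and entire in $s$. Moving the paths to the real axis gives $W_\pm=V_+-e^{\pm\pi\ii s}V_0+e^{\pm2\pi\ii s}V_-$, also for $\eta=0$. Therefore
\[
V_+-\frac{V_0}{2\cos\pi s}=\frac{e^{2\pi\ii s}W_--e^{-2\pi\ii s}W_+}{2\ii\sin2\pi s}.
\]
This is the remaining part of $H$. It does not depend on $w$, and it has at most simple poles in $\frac12\IZ$. The left-hand side shows that there is no pole at a positive integer.
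\end{proof}

\begin{prop}\label{sumG}
Let $\mathcal C$ consist of the rays $R+e^{\pm3\pi\ii/4}[0,\infty)$, oriented upwards. For $m\ge1$ put
\[
\beta_{\pm m}(f)=\frac1\ii\int_{\mathcal C}v^{-2s}\,\Psi(\eta,\mp\ii v)\,e^{2\pi mv}\,\dx v.
\]
These functionals are holomorphic in $s$. For bounded $s$ and small real $\eta$ they satisfy $\norm{\partial_\eta^k\beta_{\pm m}}\le C_1^{k+1}k!^2e^{2\pi mR}$. If $\eta>0$, $\re(s)>1/2$ and $\abs{\im w}<M$, then
\[
\sum_{n\in\IZ}G(w+n)=\kappa\,\beta(f)+\sum_{m\ne0}e^{-\pi^2\abs m/\eta}\,e^{2\pi\ii mw}\,\beta_m(f).
\]
\end{prop}
\begin{proof}
On $\mathcal C$ we have $\abs v\ge R_0$, and $\ii v\in\Theta$ outside a bounded part of $\mathcal C$. So \eqref{cauchy} applies for small $\eta$, and it gives the bound as before.

For the identity we may take $s$ and $w$ real and use Poisson summation. The substitution $p=-\eta\tanh\eta u$ gives $\int G=\kappa\beta(f)$. For $m\ge1$, the substitution $u=\ii v-\pi\ii/2\eta$ gives
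\[
\int_\IR G(u)e^{-2\pi\ii mu}\dx u=\frac{e^{-\pi^2m/\eta}}\ii\int_{\re v=\pi/2\eta}\Bigl(\frac\eta{\sin\eta v}\Bigr)^{2s}f(\ii\eta\cot\eta v)\,e^{2\pi mv}\,\dx v.
\]
Between this line and $\mathcal C$, the distance from $v$ to $\pi\IZ/\eta$ is at least $R/\sqrt2$. Hence $\eta\cot\eta v=\Ord(\eta+1/R)$ there. The integrand is holomorphic and decays exponentially in this region, so we may move the line to $\mathcal C$. This gives $\beta_m(f)$. Negative $m$ follow from the reflection $u\mapsto-u$.
\end{proof}

\subsection{Geometrically finite surfaces}
For $\phi\to\phi'$ let $g_{\phi\phi'}=z_{\phi'}\circ z_\phi^{-1}$. This is a decreasing real M\"obius map. We let $L=L(\lambda,s)$ act on families $f=(f_\phi)_{\phi\in\mathcal O}$ of functions by
\begin{equation}\label{L}
(Lf)_\phi(z)=\sum_{\phi\to\phi'}\bigl(-g_{\phi\phi'}'(z)\bigr)^s\,f_{\phi'}\bigl(g_{\phi\phi'}(z)\bigr).
\end{equation}
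In other words, $L$ adds up the densities $f_{\phi'}\abs{\dx z_{\phi'}}^s$ of all successors.

We make the summands explicit. Let $\phi''$ be the flag with the same arc as $\phi'$ and the other head. Then $z_{\phi'}z_{\phi''}$ is a constant $c>0$. Put $l'=l_{\phi''}$ and $\eta=\abs{l'}/2$, and introduce the coordinate $p$ by
\[
z_{\phi'}=-c\,(p+l'/2),\qquad \tilde f_{\phi'}(p)=c^sf_{\phi'}\bigl(-c\,(p+l'/2)\bigr).
\]
These data depend only on $\phi'$. If $\fa$ is the tail side of $\phi'$, then in this coordinate
\begin{equation}\label{pcoord}
J_\fa=[-\eta,\eta],\qquad\omega_\fa=\abs{\dx p}/\abs{p^2-\eta^2}.
\end{equation}
Write $z_\phi=[y]$ and $l=l_\phi$. There are two cases.
\begin{itemize}
\item A non-crossing successor has a foot $[t]$ with $t>0$. Then $l'=l$ and $z_{\phi''}=[y-t]$, so that $p=\eta\coth\eta(t-y)$.
\item A crossing successor has a foot $2o-[t]$ with $t\in\IR$. Then $l'=-l>0$ and $z_{\phi''}=-(1+e^{l'(t-y)})/l'$, so that $p=-\eta\tanh\eta(t-y)$.
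\end{itemize}
The successors in a given class of $\mathcal O$ differ by integer shifts of $t$. So each non-zero block of $L$ has one of the forms
\begin{equation}\label{blocks}
(1+lz)^{-s}\sum_{n\ge0}F(t+n-y),\qquad(1+lz)^{-s}\sum_{n\in\IZ}G(t+n-y),
\end{equation}
where $F$ and $G$ are formed from $\tilde f_{\phi'}$ as in \eqref{FG}. In both cases the classes $\phi$ and $\phi'$ have opposite signs. The first form occurs if the head side of $\phi$ and the tail side of $\phi'$ are the same side. The second occurs if they are the two sides of an interior curve $d$, and $l_\phi<0$. By lemma \ref{analytic}, the numbers $c$, $l$, $l'$ are analytic in $\mu$, and so is $t$ in the first case. In the second case $t$ is the sum of $\pm\tau(d)$ and an analytic function of $\mu$.

We choose the domains once and for all at $\lambda_0$. Let $U_\phi\subset\IC$ be the open disc with diameter $(x_{-2},x_*)$ in the coordinate $z_\phi$. Here $x_*$ is positive and smaller than the third vertex of the triangle below the gap $(0,x_1)$. The closure of $U_\phi$ does not contain $o$, so $y$ is holomorphic near it. Complex powers are continued from the real diameter.

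\begin{lem}\label{contraction}
There are open discs $U'_\phi\Subset U_\phi$, containing $0$, such that $g_{\phi\phi'}(\overline{U_\phi})\subset U'_{\phi'}$ for all $\phi\to\phi'$ and all $\lambda$ near $\lambda_0$. The twists along $S^\circ$ may be arbitrary.
\end{lem}
\begin{proof}
Let $\lambda=\lambda_0$, and let $\phi'$ have the foot $x$. In the coordinate $z_\phi$, the diameter of $U_{\phi'}$ contains all real numbers to the left of the third vertex below $(x^-,x)$. That vertex exceeds $x_*$. So $g_{\phi\phi'}$ maps the closed diameter of $U_\phi$ into that of $U_{\phi'}$, avoiding the endpoints, and therefore maps $\overline{U_\phi}$ into $U_{\phi'}$. For any finite set of non-crossing successors this persists near $\lambda_0$.

For the remaining non-crossing successors we use $\abs{\eta\coth\eta u-\eta}\le1/\re u$. If $t$ is large, the image is uniformly close to the point $p=\eta$. This point is $z_\phi=\infty$ if $l\le0$, and $z_\phi=o<0$ if $l>0$. At $\lambda_0$ it lies in the closure of $I_*(\phi')$, hence in $U_{\phi'}$, and it moves continuously.

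For crossing successors $\eta$ is small and $\im(t-y)$ is bounded. So the image lies within $\Ord(\eta)$ of $0\in U_{\phi'}$.
\end{proof}

Let $\mathcal H$ be the direct sum of the Bergman spaces of the $U_\phi$, $\phi\in\mathcal O$. Restriction from $\mathcal H$ to $\bigoplus H^\infty(U_\phi')$ is nuclear. So every bounded operator $\bigoplus H^\infty(U'_\phi)\to\bigoplus H^\infty(U_\phi)$ induces a trace class operator on $\mathcal H$, and its operator norm controls the trace norm. By \eqref{blocks}, the series \eqref{L} converges absolutely in trace norm if $\re(s)>1/2$.

\begin{thm}\label{determinant}
If $\re(s)>1$, the spectral radius of $L$ is less than $1$, and
\[
\det(1-L)=\Zeta_\lambda(s)\Big/\prod_{d\in S^*}\Zeta_{d,\lambda}(s).
\]
\end{thm}
\begin{proof}
If a holomorphic map $g$ sends a closed disc into its interior, the operator $f\mapsto a\cdot f\circ g$ has trace $a(z_*)/(1-g'(z_*))$, where $z_*$ is the fixed point \cite{ruelle,mayer}. For a chain $\phi_0\to\dots\to\phi_n=\gamma\phi_0$, the composite of the maps $g$ is $\gamma^{-1}$ in the coordinate $z_{\phi_0}$. So this chain contributes $e^{-s\ell(\gamma)}/(1-e^{-\ell(\gamma)})$ to $\tr L^n$.

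By lemma \ref{periodic}, the elements that occur are the powers $\gamma_0^m$ of primitive hyperbolic elements whose axes are not leaves. If $\gamma_0$ shifts its chain by $n_0$, the conjugacy class of $\gamma_0^m$ occurs exactly $n_0$ times, with $n=mn_0$. Thus for small $x$
\[
\det(1-xL)=\exp\Bigl(-\sum_{[\gamma_0]}\sum_{m\ge1}\frac{x^{mn_0}}m\,\frac{e^{-sm\ell(\gamma_0)}}{1-e^{-m\ell(\gamma_0)}}\Bigr).
\]
The series converges absolutely for $\abs x\le1$. So the determinant has no zero in this disc, and $x=1$ gives the formula.
\end{proof}

For $i\in\tilde S$ and a sign $\epsilon$, define $\ve_i^\epsilon\in\mathcal H$ as follows. Its $\phi$-component is $(1+l_\phi z)^{-s}$ if $\phi$ has head side $i$ and sign $\epsilon$, and is $0$ otherwise. This component represents the density $\omega^s$ of the head side. Define also the functional
\[
\beta_i^\epsilon(f)=\sum_{\phi'}\beta(\tilde f_{\phi'}),
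\]
where $\phi'\in\mathcal O$ runs through the classes with tail side $i$ and sign $-\epsilon$. Finally put
\[
b(s)=\sqrt\pi\,\frac{\Gamma(s-1/2)}{\Gamma(s)},\qquad
\Zeta^*(\mu,s)=\prod_{d\in S^*\setminus S}\Zeta_{d,\lambda}(s).
\]

\begin{thm}\label{splitting}
There are matrices $M^\pm$ with $M^++M^-=b(s)X$, and trace class operators $A(\mu,q,q',s)$, with the following properties.
\begin{enumerate}
\item If $\re(s)>1/2$, $s\notin\Pol$ and $q=(q_d)_{d\in S^\circ}$, then
\[
L(\lambda,s)=A(\mu,q,\bar q,s)+\sum_{\epsilon=\pm}\ \sum_{i,j\in\tilde S}M^\epsilon_{ij}\,\ve_i^\epsilon\beta_j^\epsilon.
\]
\item The family $A$ is regular away from $\Pol$ and from the zeros of $\Zeta^*(\mu_0,\cdot)$. It is meromorphic in $s$ with simple poles, and the ranks of the residues are bounded in terms of the topological type. At a point outside $\Pol$, the rank is at most the order of vanishing of $\Zeta^*(\mu,\cdot)$.
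\item Reversing the spiralling at $d\in S$ changes $A|_{q_d=q_d'=0}$, $\ve_i^\epsilon$ and $\beta_i^\epsilon$ by the substitution $\ell(d)\mapsto-\ell(d)$.
\end{enumerate}
\end{thm}
\begin{proof}
Consider first the blocks \eqref{blocks} that belong to a curve $d\in S$. For small $\rho$, the map $f_{\phi'}\mapsto\tilde f_{\phi'}$ from $H^\infty(U'_{\phi'})$ to $H^\infty(\abs p<\rho)$ is analytic in $(\mu,s)$. So are multiplication by $(1+lz)^{-s}$, each single non-crossing summand, and the substitution $w=t-y$ in the first form, if $M$ is large. We apply propositions \ref{sumF} and \ref{sumG} with $\eta=\ell(d)/2$, and assign everything to $A$ except the terms containing $\kappa\beta$.

In the second form $t\mp\tau(d)$ is analytic in $\mu$. So the sum over $m\ne0$ is a power series in $q_d$ plus a power series in $\bar q_d$, both without constant term. We replace $\bar q_d$ by $q_d'$. The bound for $\beta_m$ shows that the result is regular on $\IC$.

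Write $\kappa_i=\ell(i)^{2s-1}\mathrm B(s,s)$. The terms with $\kappa\beta$ give $M^\epsilon_{ii}=\kappa_i/(2\cos\pi s)$ for both signs. If $j$ is the side opposite to $i$, they give $M^\epsilon_{ij}=\kappa_i$ for the one sign with $l_\phi<0$. All other entries vanish. Thus $M^+_{ij}+M^-_{ij}=\kappa_j\Sigma_{ij}$, which is $b(s)X_{ij}$ by the duplication formula.

The blocks that belong to $d\in S^*\setminus S$ are assigned to $A$ entirely. Here $d$ bounds a funnel, and $\ell=\ell(d)$ stays away from $0$. The function $\tilde f_{\phi'}$ is holomorphic near $p=\ell/2$, so $F(u)=\sum_{k\ge0}a_k(f)e^{-(s+k)\ell u}$ for large $\re u$. The functionals $a_k$ are analytic in $(\mu,s)$ and grow at most exponentially in $k$. For large $R$,
\[
\sum_{n\ge R}F(w+n)=\sum_{k\ge0}a_k(f)\,\frac{e^{-(s+k)\ell(w+R)}}{1-e^{-(s+k)\ell}}.
\]
This is analytic apart from simple poles at $s=-k+2\pi\ii m/\ell$, with residue $a_k(f)e^{-2\pi\ii mw}/\ell$. If $\phi$ has sign $\epsilon$, then $w=t-y\equiv\epsilon(\vartheta'-\vartheta(z))$ modulo $1$, where $\vartheta'$ is the coordinate of the foot of $\phi'$. So the residue is a product of a factor depending on $\phi'$ and a factor depending on $(\phi,z)$. All blocks with given $d$ and $\epsilon$ together therefore have a residue of rank at most one. As $\Zeta_{d,\lambda}$ has a double zero at this point, 2 follows.

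Part 3 follows from lemma \ref{analytic}. Indeed, $H$ and $\beta$ are even in $\eta$, and the crossing blocks at $d$ contribute nothing to $A$ if $q_d=q'_d=0$.
\end{proof}

\section{Applications}\label{applications}
\subsection{The approximate scattering matrix}\label{eisenstein}
We recall the definitions of \cite[section 3.1]{schulze}. The half-plane bounded by $K_\fa$, which is all of $\IH$ for a cusp, has coordinates $(x,a)$, $a<0$, with the metric $(\ell^2+a^2)\dx x^2+(\ell^2+a^2)^{-1}\dx a^2$. The function
\[
h(\ell,s)=\abs a^{-s}\,{}_2F_1\bigl(\tfrac s2,\tfrac{s+1}2;s+\tfrac12;-\ell^2/a^2\bigr)
\]
is an eigenfunction of the Laplacian there, with eigenvalue $s(1-s)$. Let $h_\fa$ be its extension by zero to $\IH$. For $\re(s)>1$, the approximate Eisenstein function of $i\in\tilde S$ is $E_i=\sum_\fa h_\fa$, where $\fa$ runs through the lifts of $i$. The matrices $C$ and $D$ are defined by writing the constant Fourier term of $E_i$ on the half-collar of the side $j$ as
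\[
D_{ij}\,h(\ell(j),s)+C_{ij}\,h(\ell(j),1-s).
\]
They continue meromorphically to $\IC$ and satisfy \eqref{DCX}.

Schulze constructs $E_i$ by cutting off $h$ and correcting the error with the resolvent. This gives the same function, because for $\re(s)>1$ the resolvent kernel of $Y_\lambda$ is the sum of the translates of that of the cylinder. He also includes all funnels in the index set. Our matrices are the principal submatrices for $\tilde S$, and \eqref{DCX} restricts to them since $X$ is block diagonal.

For a density $\psi=f(p)\abs{\dx p}^s$ near $J_\fa$, in a coordinate as in \eqref{pcoord}, put
\[
\beta_\fa(\psi)=\kappa^{-1}\int_{J_\fa}\psi\,\omega_\fa^{1-s}\quad\text{if }\eta>0,\qquad\beta_\fa(\psi)=f(0)\quad\text{if }\eta=0.
\]
This does not depend on the coordinate. By \eqref{beta} it equals $\beta(f)$ whenever the latter is defined.

\begin{prop}\label{scattering}
Let $s>1$, $s\notin\Pol$. For $i,j\in\tilde S$ and all four choices of the signs $\epsilon,\epsilon'$,
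\[
b(s)\,\beta_i^\epsilon\bigl((1-L)^{-1}\ve_j^{\epsilon'}\bigr)=C_{ij}(\lambda,s).
\]
\end{prop}
\begin{proof}
Let $N_{ij}=\sum\beta_\fa(\omega_\fb^s)$, summed over the $\Gamma$-orbits of pairs of lifts $\fa$ of $i$ and $\fb$ of $j$ with $J_\fa\cap J_\fb=\emptyset$. By theorem \ref{determinant} we may expand $(1-L)^{-1}$ into its Neumann series. This writes $\beta_i^\epsilon((1-L)^{-1}\ve_j^{\epsilon'})$ as a sum over $\Gamma$-orbits of finite chains with prescribed signs at both ends. A chain from $\fa$ to $\fb$ contributes $\beta_\fa(\omega_\fb^s)>0$. By lemma \ref{finite} the sum is $N_{ij}$.

It remains to show $C_{ij}=b(s)N_{ij}$. Let $P_z=\im z\,\abs{z-u}^{-2}\abs{\dx u}$ be the Poisson density of $z\in\IH$. For a lifted side $\fb$ and $z$ in its half-plane, we claim that
\begin{equation}\label{poisson}
\beta_\fb(P_z^s)=h(\ell,s),\qquad
\int_{K_\fb}P_z^s\,\omega_\fb^{1-s}\ \in\ b(s)\,h(\ell,1-s)+\IC\,h(\ell,s).
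\end{equation}
For a cusp the left-hand sides are $(\im z)^s$ and $b(s)(\im z)^{1-s}$. If $\ell>0$, they are eigenfunctions that depend on $a$ only. Take $K_\fb=(0,\infty)$, $\omega_\fb=\abs{\dx u}/\abs{\ell u}$ and $z=1+\ii\delta$, so that $\abs a=\ell/\delta$. As $\delta\to0$, the two functions are asymptotic to
\[
\kappa^{-1}\ell^{s-1}\delta^s\int_0^\infty\frac{u^{s-1}\,\dx u}{(1+u)^{2s}}=\abs a^{-s}
\qquad\text{and}\qquad
\ell^{s-1}\delta^{1-s}\int_\IR\frac{\dx u}{(1+u^2)^s}=b(s)\abs a^{s-1}.
\]
This proves \eqref{poisson}.

Let $z$ lie in the half-collar of a lift $\fb$ of $j$. Apart from $\fa=\fb$, the summands of $E_i$ that do not vanish at $z$ are those with $J_\fa\subset K'$, where $K'$ is either $K_\fb$ or the interior of $J_\fb$. Let $\varphi_t$ be the flow $x\mapsto x+t$ that belongs to $\fb$. It preserves $\omega_\fb$ and is transitive on $K'$. So the orbit of $\fa$ under the stabiliser of $\fb$ contributes
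\[
\int_\IR\beta_\fa\bigl(P^s_{\varphi_tz}\bigr)\,\dx t=\beta_\fa(\omega_\fb^s)\int_{K'}P_z^s\,\omega_\fb^{1-s}
\]
to the constant term. By \eqref{poisson}, the coefficient of $h(\ell,1-s)$ in this expression is $b(s)\beta_\fa(\omega^s_\fb)$ if $K'=K_\fb$, and $0$ otherwise.
\end{proof}

\subsection{The Selberg Zeta function}
For an arbitrary matrix $T$ indexed by $\tilde S$, put
\[
\F(\lambda,s;T)=\Q(\lambda,s)\,\det\bigl(D(\lambda,s)-C(\lambda,s)\,T\bigr).
\]
By \eqref{DCX} this function contains both quotients of the introduction:
\begin{equation}\label{special}
\begin{gathered}
\F(\lambda,s;0)=\det D\cdot\Q,\qquad\F(\lambda,s;X)=\Q,\\
\F(\lambda^0,s;T)=\Zeta_{\lambda^0}(s)\det(1-\Phi T).
\end{gathered}
\end{equation}

\begin{thm}\label{main}
For each $T$ there is a function $\hat\F(\mu,q,q',s;T)$, regular on $\IC\setminus\Pol$, such that
\[
\F(\lambda,s;T)=\hat\F(\mu,q,\bar q,s;T),\qquad q=(q_d)_{d\in S^\circ}.
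\]
Consequently, the following holds locally uniformly in $s\in\IC\setminus\Pol$.
\begin{enumerate}
\item $\F$ is a convergent power series in $q$ and $\bar q$, with coefficients of Gevrey class $2$ in $\mu$.
\item $\F$ is of Gevrey class $2$ in $\lambda$ up to the boundary. For $d\in S$, its Taylor series at $\ell(d)=0$ contains only even powers of $\ell(d)$.
\item $\F(\lambda,s;T)=\Zeta_{\lambda^0}(s)\det(1-\Phi T)+\Ord(\abs\ell^2)$.
\end{enumerate}
There is an integer $n_0$, depending only on the topological type, such that all this holds on $\IC$ after multiplication by $(\sin2\pi s)^{n_0}$.
\end{thm}
\begin{proof}
We define
\begin{equation}\label{Fhat}
\hat\F=\Zeta^*(\mu,s)\,\det\Bigl(1-A(\mu,q,q',s)-b(s)\sum_{i,j}T_{ij}\,\ve_i^+\beta_j^+\Bigr).
\end{equation}
By theorem \ref{splitting} and (A1), this is regular away from $\Pol$ and the zeros of $\Zeta^*(\mu_0,\cdot)$. By (A3), the poles of the determinant outside $\Pol$ are cancelled by $\Zeta^*$, and those in $\Pol$ have bounded order. So (A2) shows that $\hat\F$ is regular on $\IC\setminus\Pol$, and that $(\sin2\pi s)^{n_0}\hat\F$ is regular on $\IC$.

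Now let $q'=\bar q$ and $s>1$, $s\notin\Pol$. Put $N=C/b$, $B^+=M^+-bT$ and $B^-=M^-$. The operator in \eqref{Fhat} is $1-L+\sum B^\epsilon_{ij}\ve_i^\epsilon\beta_j^\epsilon$. By proposition \ref{scattering} its determinant is
\[
\det(1-L)\,\det\begin{pmatrix}1+NB^+&NB^-\\NB^+&1+NB^-\end{pmatrix}
=\det(1-L)\,\det\bigl(1+N(B^++B^-)\bigr).
\]
Here $1+N(B^++B^-)=1+C(X-T)=D-CT$, and $\Zeta^*\det(1-L)=\Q$ by theorem \ref{determinant}. So $\hat\F=\F$ for these $s$, and for the others by analytic continuation.

Part 1 is the Taylor expansion of $\hat\F$ in $(q,q')$. The Gevrey property in 2 follows from (A1), since $q_d$ is of Gevrey class 2 in $\lambda$.

Fix $d\in S$. The function $\F$ does not depend on the direction of spiralling at $d$. By part 3 of theorem \ref{splitting}, the values of $\hat\F|_{q_d=q_d'=0}$ at $\ell(d)$ and at $-\ell(d)$ therefore both differ from $\F$ by $\Ord(e^{-2\pi^2/\ell(d)})$. If $d$ is a boundary curve, there is no variable $q_d$ and no error. So the odd Taylor coefficients vanish. This proves 2, and 3 follows from Taylor's formula and \eqref{special}.
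\end{proof}

The case $T=0$ gives the two theorems of the introduction, except for the statements on optimality. We turn to the quotient $\Q$ itself.

\begin{cor}\label{quotient}
The function $\Q$ is a polynomial in the variables $\ell(d)^{2s-1}$, $d\in S$. Its degree in each variable is at most the number of sides of $d$, and its coefficients have properties 1 and 2 of theorem \ref{main}. Locally uniformly on $\IC\setminus\Pol$,
\[
\Q(\lambda,s)=\Zeta_{\lambda^0}(s)\det(1-\Phi X)+\Ord\Bigl(\abs\ell^2\prod_{j\in\tilde S}\bigl(1+\abs{\ell(j)^{2s-1}}\bigr)\Bigr).
\]
In particular, $\Q=\Zeta_{\lambda^0}+\Ord\bigl(\abs\ell^{\min(2,\,2\re(s)-1)}\bigr)$ if $\re(s)>1/2$ and $s\notin\Pol$.
\end{cor}
\begin{proof}
By the Cauchy--Binet formula, $\F(\lambda,s;T)$ is a linear combination of the minors of $T$, including the empty one. The minors are linearly independent polynomials. So the coefficients are linear combinations of the values of $\F$ at finitely many fixed matrices, and theorem \ref{main} applies to them. Now put $T=X$, whose $j$-th column is a multiple of $\ell(j)^{2s-1}$.
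\end{proof}

\begin{prop}\label{sharp}
Let $d\in S$, and let $\lambda$ differ from $\lambda_0$ only in $\ell=\ell(d)\to0$. For all $s$ outside a discrete set, the following holds.
\begin{enumerate}
\item $(\det D\cdot\Q-\Zeta_{\lambda_0})/\ell^2$ has a non-zero limit.
\item If $\re(s)>1/2$, the exponent $\min(2,2\re(s)-1)$ in corollary \ref{quotient} cannot be increased.
\item If $\re(s)=1/2$, then $\Q$ is bounded and has no limit.
\end{enumerate}
\end{prop}
\begin{proof}
Let $a_2(s)$ be the limit in 1, which exists by theorem \ref{main}, and put $a_1(s)=-\ell^{1-2s}\Zeta_{\lambda_0}\tr(\Phi X)$. Both are meromorphic on $\IC$ and independent of $\ell$. With $\sigma=2\re(s)-1\ge0$, corollary \ref{quotient} gives
\begin{equation}\label{two}
\Q=\Zeta_{\lambda_0}+a_1(s)\,\ell^{2s-1}+a_2(s)\,\ell^2+\Ord(\ell^4+\ell^{2\sigma}).
\end{equation}
On the critical axis, $\Q$ is up to $\Ord(\ell^2)$ a fixed polynomial in $\ell^{2s-1}$ with linear coefficient $a_1$, and $\ell^{2s-1}$ runs around the unit circle. So it suffices to show that neither $a_1$ nor $a_2$ vanishes identically.

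For $s>1$ we have $\Zeta_{\lambda_0}>0$, $\Phi_{ij}\ge0$ and $\Phi_{ii}>0$, by the series $N_{ij}$. At $s=2$ the entries of $X$ on the sides of $d$ are positive. Hence $a_1(2)<0$.

Next integrate \eqref{two} over the circle $\abs{s-3/2}=1/4$. The error is $\Ord(\ell^3)$ there, and $\Q$ and $\Zeta_{\lambda_0}$ are holomorphic inside. The function $a_1$ has a simple pole at $3/2$, which comes from $1/\cos\pi s$. Comparing the coefficients of $\ell^2$, we find
\[
\operatorname{Res}_{s=3/2}a_2=-\operatorname{Res}_{s=3/2}a_1=\frac1{16}\,\Zeta_{\lambda_0}(3/2)\sum_i\Phi_{ii}(3/2)>0,
\]
where $i$ runs through the sides of $d$.
\end{proof}

Outside $\frac12\IZ$, the zeros of $\Zeta_\lambda$ are the resonances of $Y_\lambda$ \cite{bjp}. On the left of the critical axis, their limits are governed by a minor of $\Phi$.

\begin{cor}
Let $\lambda\to\lambda_0$ in such a way that the set $S'$ of curves $d\in S$ with $\ell(d)>0$ is fixed. Let $X'$ and $\Phi'$ be the principal submatrices of $X$ and $C(\lambda_0,s)$ for the sides of $S'$. Then
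\[
\Q(\lambda,s)/\det(-X')\ \longrightarrow\ \Zeta_{\lambda_0}(s)\det\Phi'(s)
\]
locally uniformly on $\{\re(s)<1/2\}\setminus\frac12\IZ$. If $\det\Phi'$ does not vanish identically, the zeros of $\Zeta_\lambda$ in this domain converge, with multiplicities, to those of $\Zeta_{\lambda_0}\det\Phi'$.
\end{cor}
\begin{proof}
The blocks of $\Sigma$ have determinant $1/\cos\pi s$ or $\tan^2\pi s$. So $X'$ is invertible in this domain, and $X'^{-1}\to0$. The minors of $X'$, divided by $\det X'$, are up to sign the complementary minors of $X'^{-1}$. Hence only the coefficient of the full minor in $\F(\lambda,s;X)$ survives in the limit, and \eqref{special} gives its value. For $d\in S$ and small $\ell(d)$, the factor $\Zeta_{d,\lambda}$ has no zero in a given compact subset of the domain. Now apply Hurwitz's theorem.
\end{proof}

The condition on $\Phi'$ holds, for example, if one funnel boundary or one separating geodesic is pinched. In these cases $\Phi'(2)$ is diagonal with positive entries.

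\subsection{Dependence on the twist}
Let $d\in S^\circ$ have the sides $i$ and $j$. Consider the geodesics $\alpha$ of $Y_{\lambda_0}$ that join the cusp $i$ to the cusp $j$. Let $2\log c_\alpha\ge0$ be the length of $\alpha$ between the horocycles of length one at its two ends. Let $\theta_\alpha\in\IR/\IZ$ be the sum of the coordinates $\vartheta_i$ and $\vartheta_j$ of these ends. With the modified Bessel function $\mathrm I_\nu$, put
\[
\mathcal K(s)=4\pi\sum_\alpha\frac{e^{-2\pi\ii\theta_\alpha}}{c_\alpha}\,\mathrm I_{2s-1}\Bigl(\frac{4\pi}{c_\alpha}\Bigr),\qquad\re(s)>1.
\]
The series converges absolutely by comparison with $N_{ij}=\sum c_\alpha^{-2s}$. Series of this kind are familiar from the Fourier expansion of the resolvent \cite{fay}.

\begin{thm}\label{twist}
Let $\lambda$ differ from $\lambda_0$ only in $\ell=\ell(d)$ and $\tau=\tau(d)$. If $\re(s)>1$ and $s\notin\Pol$, then
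\[
\lim_{\ell\to0}\ e^{2\pi^2/\ell}\int_0^1\Q(\lambda,s)\,e^{-2\pi\ii\tau}\,\dx\tau=-\Zeta_{\lambda_0}(s)\,\mathcal K(s),
\]
and the same holds for $\det D\cdot\Q$. If the shortest geodesic $\alpha$ exists and is unique, then $\mathcal K$ does not vanish identically. Whenever $\mathcal K(s)\ne0$, the function $\det D\cdot\Q$ is of no Gevrey class $\sigma<2$ near $\lambda_0$.
\end{thm}
The shortest geodesic is unique, for instance, if $i$ and $j$ lie on the same thrice punctured sphere. This occurs in degenerations of compact surfaces of every genus at least two.

\begin{proof}
We have $X\to0$. By theorem \ref{main}, both limits equal the derivative of $\hat\F$ with respect to $q_d$ at $\mu=\mu_0$, $q=q'=0$ and $T=0$. At this point $A$ is the operator $L$ of $Y_{\lambda_0}$. So the derivative is
\[
-\Zeta_{\lambda_0}(s)\,\tr\bigl((1-L)^{-1}\partial_{q_d}A\bigr).
\]
Consider the crossing blocks in which $\phi$ has head side $i$, and let $\epsilon$ be the sign of these $\phi$. If the foot of $\phi'$ has the coordinate $\vartheta_j=\vartheta'$, the gluing rule gives $t-y\equiv\epsilon(\tau-\vartheta'-\vartheta_i)$ modulo $1$. So $q_d$ arises from $m=\epsilon$ in proposition \ref{sumG}. These blocks contribute to $\partial_{q_d}A$ the rank one operator
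\[
f\longmapsto e^{-2\pi\ii\vartheta_i}\,\ve_i^\epsilon\cdot\sum_{\phi'}\frac{e^{-2\pi\ii\vartheta'}}\ii\int_{\mathcal C}v^{-2s}\,\tilde f_{\phi'}(\ii\epsilon/v)\,e^{2\pi v}\,\dx v,
\]
where $\phi'$ has tail side $j$ and sign $-\epsilon$. At $\eta=0$ we have $1/p=\epsilon(\vartheta'-\vartheta_j)$. So $p=\ii\epsilon/v$ means $\vartheta_j=\vartheta'+\ii v$, and then $e^{-2\pi\ii\vartheta'}e^{2\pi v}=e^{-2\pi\ii\vartheta_j}$.

As in proposition \ref{scattering}, lemma \ref{finite} writes the corresponding trace as a sum with one term for each geodesic $\alpha$. In this term, $\tilde f_{\phi'}$ represents the density $e^{-2\pi\ii\vartheta_i}\abs{\dx\vartheta_i}^s$ at the other end of a lift of $\alpha$. The coordinates at the two ends are related by
\[
(\vartheta_i-a)(\vartheta_j-a')=-c_\alpha^{-2},\qquad a+a'\equiv\theta_\alpha.
\]
Put $\vartheta_j=a'+\ii u$, so that $u$ is a translate of $v$. The singular point $u=0$ lies to the left of the path, because $\tilde f_{\phi'}$ is holomorphic for $\abs p<\rho$. By Schl\"afli's integral, the term equals
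\[
\frac{e^{-2\pi\ii\theta_\alpha}}\ii\int(c_\alpha u)^{-2s}\exp\Bigl(2\pi u+\frac{2\pi}{c_\alpha^2u}\Bigr)\dx u
=e^{-2\pi\ii\theta_\alpha}\,\frac{2\pi}{c_\alpha}\,\mathrm I_{2s-1}\Bigl(\frac{4\pi}{c_\alpha}\Bigr).
\]
The blocks in which $\phi$ has head side $j$ give the same sum. This proves the formula.

As $s\to+\infty$ we have, uniformly for $c\ge1$,
\[
\Gamma(2s)(2\pi)^{1-2s}\,c^{-1}\,\mathrm I_{2s-1}(4\pi/c)=c^{-2s}\bigl(1+\Ord(1/s)\bigr).
\]
So a unique shortest geodesic dominates the series, and $\mathcal K\not\equiv0$.

Finally, the first Fourier coefficient of $\det D\cdot\Q$ in $\tau$ vanishes to infinite order at $\ell=0$. If $\mathcal K(s)\ne0$, it has the exact order $e^{-2\pi^2/\ell}$. By (A4) this excludes every Gevrey class $\sigma<2$.
\end{proof}

\appendix
\section{Gevrey functions and determinants}
We used the following standard facts.
\begin{itemize}
\item[(A1)] Analytic functions are locally of Gevrey class 2. So is $e^{-1/x}$, extended by zero to $x\le0$. By the formulas of Leibniz and Fa\`a di Bruno, the class is closed under products and compositions, also for values in Banach spaces. The Fredholm determinant is holomorphic on the trace class and bounded on bounded sets. So $\det(1-A)$ is regular if $A$ is a regular family of trace class operators.
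\item[(A2)] Suppose that a family is holomorphic in $s$ on a closed disc for each value of the other variables, and that it is regular near the boundary circle. Then it is regular inside, by Cauchy's formula.
\item[(A3)] If $B$ has rank $k$, then $\det(1-A-xB)$ is a polynomial in $x$ of degree at most $k$. So if a trace class family $A(s)$ has the polar part $\sum_nB_n(s-s_0)^{-n}$, the pole of $\det(1-A(s))$ at $s_0$ has order at most $\sum_nn\operatorname{rank}B_n$.
\item[(A4)] Let $f$ be of Gevrey class $\sigma>1$ and vanish to infinite order at $0$. Taylor's formula gives $\abs{f(x)}\le C_0^{k+1}k!^{\sigma-1}x^k$ for all $k$. The best choice of $k$ yields $f(x)=\Ord\bigl(\exp(-\delta x^{-1/(\sigma-1)})\bigr)$ for some $\delta>0$.
\end{itemize}

\end{document}
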